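\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Wl}{W_{\mathrm{loc}}}

\begin{document}

\title{On the Poincar\'{e}--Bendixson theorem for attractors of volume-contracting flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the dissipative case of the Seifert problem: must an attractor on which three-dimensional volumes are contracted contain an equilibrium or a periodic orbit? To exclude invariant tori, we assume that its second \v{C}ech cohomology vanishes. This is automatic for trapping solid tori and for fields of negative divergence on $\R^{3}$. First, we give a positive answer for every $C^{2}$ vector field in $\R^{d}$ that satisfies an analog of the mild dissipation condition of S.~Crovisier and E.~Pujals. In the proof, linking numbers force the attractor to have several sheets, and these sheets generate exponentially many separated orbits. Second, we show that possible exceptions have infinite codimension: the answer is positive for every member of a generic finite-parameter $C^{r}$ family, where $2 \leq r \leq \infty$. In particular, a $C^{\infty}$-open and dense set of nonvanishing inward fields of negative divergence on the solid torus have a periodic orbit. No cross-section, monotonicity, or domination is assumed. Whether exceptional fields exist at all remains open.
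\end{abstract}

\section{Introduction}

By the Poincar\'{e}--Bendixson theorem, a planar trapping region without equilibria contains a periodic orbit. Its natural three-dimensional analog would assert the same for a trapping solid torus. When the flow has a disc as a global cross-section, this follows from Brouwer's theorem. However, Fuller showed that there need not be a periodic orbit winding around the torus \cite{Fuller}, and the plugs with which Schweitzer \cite{Schweitzer} and K.~Kuperberg \cite{KKuperberg} disproved the Seifert conjecture remove periodic orbits altogether. Since then, the problem has been to determine which additional structures restore them, see \cite{HurderRechtman, EtnyreGhrist}. Preservation of volume is not sufficient, as was shown for $C^{1}$ flows in \cite{GKuperberg} and, very recently, for $C^{\infty}$ flows in \cite{GMPR}. Here we treat the case that is the usual one in applications, namely, contraction of volume.

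The same question arises in the dimension theory of attractors. Smith proved that contraction of areas over a global attractor forces convergence to equilibria \cite{Smith1986}, and Anikushin found a topological version of this result \cite{Anikushin}. Contraction of three-dimensional volumes is compatible with chaos, so at this level one asks for the existence of a periodic orbit. The known higher-dimensional Poincar\'{e}--Bendixson theorems do not answer this question, since they use cone conditions or monotonicity to embed limit sets into the plane \cite{Smith1980, Hirsch, MalletParetSmith}. Katok's theorem \cite{Katok}, extended to flows by Lian and Young \cite{LianYoung}, requires a measure whose zero Lyapunov exponent is simple. Pugh's closing lemma \cite{Pugh} creates a periodic orbit by a $C^{1}$-small perturbation, but its $C^{r}$ version for $r \geq 2$ is Smale's tenth problem \cite{Smale}.

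The closest earlier work is that of Crovisier and Pujals \cite{CrovisierPujals}. They proved a closing lemma for area-contracting diffeomorphisms of the disc whose stable manifolds separate the disc, a property now called mild dissipation. Their argument uses the order defined by these manifolds, and it has no evident counterpart for a flow without a cross-section. To our knowledge, it was not known even whether fields with a periodic orbit are $C^{2}$-dense among nonvanishing inward fields of negative divergence on the solid torus.

Let $X$ be a $C^{2}$ vector field on $\R^{d}$, where $d \geq 3$, and let $\varphi$ be its flow. A \textit{trapping region} is a compact connected smooth domain $\N$ on whose boundary $X$ points strictly inward. By an \textit{attractor} we mean a set $\A = \bigcap_{t \geq 0}\varphi^{t}(\N)$ with such $\N$. Let $\mathfrak{X}^{r}_{m}$ be the space $C^{r}([0,1]^{m} \times \R^{d}; \R^{d})$ of $m$-parameter families $\{X_{a}\}$, with the topology of $C^{r}$ convergence on compact sets.

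\begin{theorem}
\label{TH:Generic}
Let $2 \leq r \leq \infty$ and $m \geq 0$. Every family $\{X_{a}\}$ in a residual subset of $\mathfrak{X}^{r}_{m}$ has the following property. Let $a \in [0,1]^{m}$ be arbitrary, and let $\A$ be any attractor of $X_{a}$ such that
\begin{enumerate}
\item[1)] $\sup_{x \in \A}\|\wedge^{3}D\varphi^{T}(x)\| < 1$ for some $T>0$;
\item[2)] $\check{H}^{2}(\A;\mathbb{Q}) = 0$.
\end{enumerate}
Then $\A$ contains an equilibrium or a periodic orbit.
\end{theorem}

Both conditions hold for every attractor of a field of negative divergence on $\R^{3}$. In any dimension, they hold for every attractor lying in a global attractor that satisfies item 1), see Proposition \ref{PROP:H2}. For $m \geq 1$, item 2) cannot be dropped, because an open set of families has a normally attracting two-torus whose rotation number is irrational for some $a$. For $m=0$, we obtain the generic form of the dissipative Seifert problem.

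\begin{corollary}
\label{COR:Torus}
Let $\N \subset \R^{3}$ be a smooth solid torus and $2 \leq r \leq \infty$. Among the $C^{r}$ vector fields that point strictly inward on $\partial\N$, have no zeros in $\N$, and have negative divergence in $\N$, those with a hyperbolic periodic orbit in $\N$ form an open and dense set.
\end{corollary}

The periodic orbits in Theorem \ref{TH:Generic} are not obtained by closing a recurrent orbit. They come from a criterion that applies to an individual field. Let $\A$ satisfy item 1), and let $\mu$ be an ergodic probability measure on $\A$ whose two largest Lyapunov exponents vanish and which is not carried by a single orbit. Then $\mu$-almost every $x$ has a strong stable manifold $W(x)$ of dimension $d-2$, which we endow with its manifold topology. We call $\A$ \textit{mildly dissipative} if, for every such $\mu$, the set of $x$ for which $\{x\}$ is a connected component of $W(x) \cap \A$ is not $\mu$-null. For $d=3$, it suffices that almost every $W(x)$ has points outside $\A$ on both sides of $x$, since recurrence then produces such points arbitrarily close to $x$. This is the analog of the condition in \cite{CrovisierPujals}.

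\begin{theorem}
\label{TH:Mild}
Let $\A$ be a mildly dissipative attractor of a $C^{2}$ vector field, and suppose that it satisfies items 1) and 2) of Theorem \ref{TH:Generic}. Then $\A$ contains an equilibrium or a periodic orbit.
\end{theorem}

We do not know whether mild dissipation can be omitted here. Thus, the dissipative Seifert problem is settled below outside a set of infinite codimension, but not for every field.

In Section \ref{SEC:Prelim}, we collect the tools and show that, without equilibria and periodic orbits, the derivatives of the flow grow subexponentially.

In Section \ref{SEC:Periods}, we show that typical stable manifolds cross the attractor a second time. Otherwise, the asymptotic cycle of a measure, in the sense of Schwartzman \cite{Schwartzman}, would have arbitrarily small nonzero periods, whereas $\check{H}^{1}(\A;\mathbb{Z})$ is cyclic.

In Section \ref{SEC:Counting}, we use these crossings to construct exponentially many separated orbits. This contradiction proves Theorem \ref{TH:Mild}.

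In Section \ref{SEC:Generic}, we prove Theorem \ref{TH:Generic} by showing that a continuum of $\A$ inside a stable manifold imposes arbitrarily many independent conditions on the field.

\section{Preliminaries}
\label{SEC:Prelim}

Multiplying $X$ by a cutoff function far from $\N$, we may assume that its flow is complete. We write $x_{t} := \varphi^{t}(x)$, and $C$ denotes constants that may change from line to line. An attractor is called \textit{aperiodic} if it satisfies items 1) and 2) of Theorem \ref{TH:Generic} and contains neither equilibria nor periodic orbits.

Since $\varphi^{t}(\N)$ eventually lies in any neighborhood of $\A$, item 1) provides a rational $\lambda>0$ such that $\|\wedge^{3}D\varphi^{t}\| \leq Ce^{-\lambda t}$ on $\N$ for $t \geq 0$. We set
\[
\theta := 10^{-2}\lambda \qquad \text{and} \qquad \varepsilon := 10^{-4}\lambda.
\]

We will need three facts about ergodic probability measures $\mu$ on $\A$ and their Lyapunov exponents $\chi_{1}(\mu) \geq \dots \geq \chi_{d}(\mu)$. The first is due to Lian and Young \cite{LianYoung}, the second to Schreiber \cite{Schreiber}, and the third is the stable manifold theorem, see \cite{BarreiraPesin, Ruelle}.
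\begin{description}
\item[(ET1)] If $\mu$ is not carried by an equilibrium and zero is a simple exponent, then the support of $\mu$ lies in the closure of the union of periodic orbits.
\item[(ET2)] $\lim_{t \to +\infty} t^{-1}\sup_{x \in \N}\ln\|D\varphi^{t}(x)\| = \sup_{\mu}\chi_{1}(\mu)$.
\item[(ET3)] Let $\chi_{2}(\mu)=0$ and $\chi_{3}(\mu) \leq -\lambda$. For $x$ in an invariant set of full measure, the points whose trajectories approach that of $x$ exponentially form an injectively immersed $C^{1}$ manifold $W(x)$ of dimension $d-2$. It is tangent at $x$ to the Oseledets space of negative exponents. Two such manifolds coincide or are disjoint, and $\varphi^{t}(W(x)) = W(x_{t})$. Moreover, there are countably many compact \textit{blocks} $\mathcal{P}$ whose union has full measure, and embedded closed discs $\Wl(x) \subset W(x)$ centered at $x \in \mathcal{P}$, which depend continuously on $x \in \mathcal{P}$ in the $C^{1}$ topology and satisfy
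\begin{equation}
\label{EQ:Pesin}
|y_{t}-y'_{t}| \leq C_{\mathcal{P}}e^{-\lambda t/2}|y-y'| \qquad \text{for} \ y,y' \in \Wl(x) \ \text{and} \ t \geq 0.
\end{equation}
\end{description}

\begin{lemma}
\label{LEM:Subexp}
If $\A$ is aperiodic, then $\chi_{1}(\mu)=\chi_{2}(\mu)=0$ and $\chi_{3}(\mu) \leq -\lambda$ for every $\mu$. Moreover, $\|D\varphi^{t}\|+\|D^{2}\varphi^{t}\| \leq e^{o(t)}$ as $t \to +\infty$, uniformly on $\N$.
\end{lemma}
\begin{proof}
The direction of the field has exponent zero. A periodic orbit that meets $\N$ lies in $\A$, so this exponent is multiple by (ET1). Since $\chi_{1}+\chi_{2}+\chi_{3} \leq -\lambda$, at most two exponents are nonnegative. This proves the first claim. The bound for $D\varphi^{t}$ follows from (ET2), and the bound for $D^{2}\varphi^{t}$ then follows from the second variational equation.
\end{proof}

Some estimates must be uniform in the field. For $K \geq 1$, let $\mathfrak{T}=\mathfrak{T}(\N,\lambda,K)$ be the set of fields for which $\N$ is positively invariant, the $C^{2}$ norm on the unit neighborhood of the convex hull of $\N$ is at most $K$, and
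\begin{equation}
\label{EQ:Tame}
\|D\varphi^{t}(x)\| \leq Ke^{\varepsilon t}, \qquad \|\wedge^{3}D\varphi^{t}(x)\| \leq Ke^{-\lambda t} \qquad \text{for} \ x \in \N \ \text{and} \ t \geq 0.
\end{equation}
A field with an aperiodic attractor belongs to $\mathfrak{T}$ for all large $K$. When two fields $X,X' \in \mathfrak{T}$ are compared, primed points move under the flow $\varphi'$ of $X'$. By differentiating $s \mapsto \varphi^{t-s}(y'_{s})$, and since the path metric of $\N$ is equivalent to the Euclidean one, we obtain
\begin{equation}
\label{EQ:Compare}
|y_{t}-y'_{t}| \leq Ce^{\varepsilon t}|y-y'| + K\int_{0}^{t}e^{\varepsilon(t-s)}|(X'-X)(y'_{s})|\,ds \qquad \text{for} \ y,y' \in \N.
\end{equation}

\begin{lemma}
\label{LEM:Cover}
Let $X \in \mathfrak{T}$, $t \geq 0$, and $\rho = e^{-\lambda t/4}$. Then $\varphi^{t}(\N)$ can be covered by $C\rho^{-5/2}$ balls of radius $\rho$, where $C$ depends only on $(\N,\lambda,K)$.
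\end{lemma}
\begin{proof}
Take a large $T$ and set $\vartheta := e^{-\lambda T/4}$. The first two singular values of $D\varphi^{T}$ are at most $Ke^{\varepsilon T}$, and the others are at most $(Ke^{-\lambda T})^{1/3} \leq \vartheta$. Consider a ball of radius $\varrho \leq \varrho_{0}(K,T)$ centered in $\N$. By Taylor's formula, the image under $\varphi^{T}$ of its intersection with $\N$ can be covered by $c_{d}K^{2}e^{2\varepsilon T}\vartheta^{-2}$ balls of radius $\vartheta\varrho$ centered in $\N$, where $c_{d}$ depends only on $d$. Fix $T$ so that this number is at most $\vartheta^{-5/2}$, and iterate.
\end{proof}

The inclusions $\varphi^{t}(\N) \subset \N$ are homotopy equivalences, so $\check{H}^{*}(\A) \cong H^{*}(\N)$ by the continuity of \v{C}ech cohomology. For this property and for Alexander duality, see \cite{Spanier}. The cohomological hypothesis enters our proofs only through the following lemma.

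\begin{lemma}
\label{LEM:Cyclic}
If $\A$ is aperiodic, then $H_{d-2}(\R^{d}\setminus\A;\mathbb{Z}) \cong \mathbb{Z}$.
\end{lemma}
\begin{proof}
By Lemma \ref{LEM:Cover}, the box dimension of $\A$ is at most $5/2$, so its topological dimension is at most $2$. Together with item 2), this shows that the rational cohomology of $\N$ vanishes in degrees $\geq 2$. The self-map $\varphi^{1}$ of $\N$ is homotopic to the identity and has no fixed points, so the Euler characteristic of $\N$ is zero. Hence the free abelian group $\check{H}^{1}(\A;\mathbb{Z}) \cong H^{1}(\N;\mathbb{Z})$ has rank one. It remains to apply Alexander duality.
\end{proof}

Let us list the cases in which this hypothesis is automatic.

\begin{proposition}
\label{PROP:H2}
We have $\check{H}^{2}(\A;\mathbb{Q})=0$ in each of the following cases:
\begin{enumerate}
\item[(a)] $\N$ is a solid torus;
\item[(b)] $d=3$ and $\operatorname{div}X<0$ on $\R^{3}$;
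\item[(c)] there is a compact invariant set $\A_{0}$ that attracts all bounded sets and satisfies item 1) of Theorem \ref{TH:Generic}.
\end{enumerate}
\end{proposition}
\begin{proof}
Case (a) is clear. In case (b), the flux of $X$ out of a bounded component of $\R^{3}\setminus\N$ would be positive. So there is no such component, and Alexander duality applies. In case (c), we have $\A \subset \A_{0}$, and $\A_{0}$ has Hausdorff dimension less than $3$ by \cite{DouadyOesterle}. We use the cohomological Bendixson criterion \cite[Theorem 3.1]{Anikushin}: if a compact set of topological dimension $\leq n$ attracts a superset with trivial $\check{H}^{n}$, then each of its compact invariant subsets has trivial $\check{H}^{n}$. Here $n=2$ and the superset is a ball.
\end{proof}

Finally, we describe stable directions over finite time. Let $X \in \mathfrak{T}$, $x \in \N$, and $\Phi_{t} := D\varphi^{t}(x)$. For a subspace $E \subset \R^{d}$ of codimension two, set $E_{t} := \Phi_{t}E$, and let $J_{t}=J_{t}(x,E)$ be the absolute value of the determinant of the induced map $\R^{d}/E \to \R^{d}/E_{t}$. It is multiplicative along trajectories, and
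\begin{equation}
\label{EQ:J}
J_{t} \leq \|\wedge^{2}\Phi_{t}\|, \qquad \|\Phi_{t}|_{E}\| \, J_{t} \leq \|\wedge^{3}\Phi_{t}\|.
\end{equation}
We call $E$ \textit{$(L,T)$-stable} at $x$, where $T \leq \infty$, if $J_{t} \geq L^{-1}e^{-\theta t}$ for $0 \leq t \leq T$. In this case, the orthogonal projectors $P$ onto $E$ and $P^{\perp}$ onto $E^{\perp}$ satisfy
\begin{equation}
\label{EQ:Green}
\|P^{\perp}\Phi_{t}^{-1}\| \leq Ce^{2\theta t}, \qquad \|\Phi_{t}P\Phi_{s}^{-1}\| \leq Ce^{-\lambda(t-s)+5\theta t} \qquad \text{for} \ 0 \leq s \leq t \leq T,
\end{equation}
where $C=C(K,L)$. Indeed, the inverse of the induced two-dimensional map has norm at most $\|\Phi_{t}\|/J_{t}$, which gives the first bound. Hence the projector $\Phi_{s}P\Phi_{s}^{-1} = I-\Phi_{s}P^{\perp}\Phi_{s}^{-1}$ onto $E_{s}$ has norm at most $Ce^{3\theta s}$. By \eqref{EQ:J}, the norm of $\Phi_{t}\Phi_{s}^{-1}$ on $E_{s}$ is at most $Ke^{-\lambda(t-s)}J_{s}/J_{t}$, and the second bound follows.

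\section{Periods of invariant measures and sheets of the attractor}
\label{SEC:Periods}

In this section and the next, we suppose that $\A$ is aperiodic. Let $S$ be a compact subset of the interior of a $C^{1}$-embedded $(d-2)$-disc. We call $S$ \textit{essential} if $\iota(S)$ meets $\A$ for every embedding $\iota$ of the disc that is sufficiently $C^{1}$-close to the inclusion. This property depends only on a neighborhood of $S$ in the disc, and it is preserved by the flow. Informally, it means that a sheet of $\A$ crosses $S$.

\begin{proposition}
\label{PROP:Sheets}
Let $\A$ be aperiodic and mildly dissipative, and let $\mu$ be an ergodic probability measure on $\A$. Then, for $\mu$-almost every $x$, each neighborhood of $x$ in $W(x)$ contains an essential set that does not contain $x$.
\end{proposition}
\begin{proof}
We may assume that each block $\mathcal{P}$ is the support of $\mu|_{\mathcal{P}}$. Choose a block and a point $x^{*} \in \mathcal{P}$ such that $\{x^{*}\}$ is a component of $W(x^{*}) \cap \A$. Suppose that, for some $x \in \mathcal{P}$, the disc $\Wl(x)$ contains an essential set missing $x$. Then the same holds for all nearby points of $\mathcal{P}$. Almost every backward trajectory visits these points at arbitrarily large times, and the claim follows from \eqref{EQ:Pesin}. So we assume that there is no such $x \in \mathcal{P}$ and derive a contradiction.

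\smallskip
\textit{Step 1: a local section.} By \eqref{EQ:Pesin}, $X(x^{*})$ is not tangent to $W(x^{*})$. Choose $C^{1}$ coordinates $(h,u,\tau) \in \R^{d-2}\times\R\times\R$ centered at $x^{*}$ in which $X=\partial_{\tau}$ and $\Wl(x^{*})$ is given by $u=\tau=0$. By the choice of $x^{*}$, there are a small compact connected smooth domain $U \subset \R^{d-2}$, containing $0$ in its interior, and $\delta>0$ such that
\begin{equation}
\label{EQ:Sides}
(\partial U \times [-\delta,\delta]\times\{0\}) \cap \A = \emptyset.
\end{equation}
Set $\Sigma := U\times[-\delta,\delta]\times\{0\}$, and write $\mu = \bar\mu\times d\tau$ in these coordinates.

Let $\mathcal{P}_{0}$ be a small neighborhood of $x^{*}$ in $\mathcal{P}$. For $x \in \mathcal{P}_{0}$, a piece of $\Wl(x)$ projects along $\tau$ onto the graph $\Gamma_{x} \subset \Sigma$ of a $C^{1}$ function $u_{x} \colon U \to (-\delta,\delta)$, and $x$ projects to a point $\bar{x}$ near the origin. By (ET3), the intersection of two such graphs is open in each of them. Hence they coincide or are disjoint.

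We have $\bar\mu(\Gamma_{x})=0$. Otherwise, $\bigcup_{|s| \leq 1}\varphi^{s}(\Wl(x))$ would have positive measure. Its forward images have the same measure and, along a subsequence, shrink to an orbit segment. So some orbit would have positive measure and would be periodic.

\smallskip
\textit{Step 2: close returns.} For $x \in \mathcal{P}_{0}$, let $F(x)$ be the $\bar\mu$-measure of the part of $\Sigma$ below $\Gamma_{x}$. This is a continuous function. Two graphs with the same value of $F$ bound a $\bar\mu$-null closed region, and countably many such regions cover all graphs with this value. Thus, the level sets of $F$ are $\mu$-null.

Fix a $\mu$-typical orbit $\mathcal{O}$. For any $n \geq 2$, it contains $2n$ points of $\mathcal{P}_{0}$, separated by arbitrarily long times, at which $F$ takes distinct values. Orient their stable discs by the coordinate $h$. For some $n$ of these points, the flow preserves the orientations between them, and for two of the latter, the values of $F$ differ by at most $\bar\mu(\Sigma)/(n-1)$. So there are $x,x' \in \mathcal{O}\cap\mathcal{P}_{0}$ such that $x'=\varphi^{t}(x)$ with $t$ arbitrarily large, $\varphi^{t}$ preserves the orientation of the discs, and
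\[
\sigma := |F(x')-F(x)|
\]
is positive and arbitrarily small.

\smallskip
\textit{Step 3: a cycle outside the attractor.} By \eqref{EQ:Pesin}, sliding along the flow gives an orientation-preserving embedding $H$ of $\Gamma_{x}$ into the interior of $\Gamma_{x'}$ with $H(\bar{x})=\bar{x}'$. Let $B$ be the $(d-1)$-chain swept out by the orbit segments from $\Gamma_{x}$ to $H(\Gamma_{x})$, and let $R$ be the part of $\Sigma$ between $\Gamma_{x}$ and $\Gamma_{x'}$. By \eqref{EQ:Sides} and the invariance of $\A$, with suitable orientations and up to chains disjoint from $\A$,
\[
\partial(R-B) = (\Gamma_{x'}-\Gamma_{x})-(H(\Gamma_{x})-\Gamma_{x}) = S,
\]
where $S$ is the closure of $\Gamma_{x'}\setminus H(\Gamma_{x})$. Note that $\bar{x}' \notin S$ and $\partial S \cap \A = \emptyset$.

By our assumption, a small compact neighborhood of the lift of $S$ to $\Wl(x')$ is not essential. A $C^{1}$-small perturbation of the disc still projects onto a graph. Hence there are functions $\tilde{u}$, arbitrarily close to $u_{x'}$, whose graphs over the $h$-projection of $S$ miss $\A$. Let $R'$ be the chain in $\Sigma$ between $S$ and such a graph. For $\tilde{u}$ close enough to $u_{x'}$, the cycle
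\[
z := \partial(R-B+R')
\]
lies in $\R^{d}\setminus\A$. Since $\bar\mu(\Gamma_{x'})=0$, we may also assume that the support of $R'$ has $\bar\mu$-measure less than $\sigma/2$.

\smallskip
\textit{Step 4: linking numbers.} Fix a recurrent point $y \in \A\setminus\Sigma$ that is generic for $\mu$ and whose orbit misses the countably many graphs corresponding to points of $\mathcal{O}\cap\mathcal{P}_{0}$. Choose $T_{i} \to +\infty$ with $y_{T_{i}} \to y$, and let $c_{i}$ be the orbit segment from $y$ to $y_{T_{i}}$ closed by a straight segment. These choices do not depend on $x$ and $x'$. For large $i$, the curve $c_{i}$ misses $B$ and crosses $\Sigma$ in one direction only. Since $\bar\mu(R)=\sigma$ and $\bar\mu(\partial R)=0$, we obtain
\begin{equation}
\label{EQ:Link}
\sigma/2 \leq \liminf_{i \to \infty}\frac{|\operatorname{lk}(c_{i},z)|}{T_{i}} \leq 3\sigma/2.
\end{equation}

Let $z_{0}$ generate the group in Lemma \ref{LEM:Cyclic}. Then $z$ is homologous in $\R^{d}\setminus\A$ to $n(z)z_{0}$ for an integer $n(z)$. Since $c_{i}$ eventually lies in any neighborhood of $\A$, we have $\operatorname{lk}(c_{i},z)=n(z)\operatorname{lk}(c_{i},z_{0})$ for large $i$. One application of \eqref{EQ:Link} shows that $\sigma_{0} := \liminf |\operatorname{lk}(c_{i},z_{0})|/T_{i}$ is positive. Then, for every cycle constructed above, \eqref{EQ:Link} gives $n(z) \neq 0$ and hence $3\sigma/2 \geq \sigma_{0}$. This is impossible, since $\sigma$ can be arbitrarily small.
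\end{proof}

\section{Branching of backward trajectories}
\label{SEC:Counting}

Here we prove Theorem \ref{TH:Mild}. The second sheet from Proposition \ref{PROP:Sheets} allows us to change the past of a trajectory while almost preserving its future. To repeat this operation, we need stable manifolds along trajectories that are not typical for any measure.

\subsection{Stable discs over finite time}

As in \cite{CrovisierPujals}, we obtain discs of uniform size at times selected by the argument of Pliss \cite{Pliss}. The discs are constructed by the Lyapunov--Perron method.

\begin{lemma}
\label{LEM:Disc}
Fix $L$. To each subspace $E$ that is $(L,T)$-stable at $x \in \A$, one can assign a $C^{1}$-embedded $(d-2)$-disc $\Delta(x,E,T)$ centered at $x$ so that the following holds:
\begin{enumerate}
\item[1)] $|y_{t}-x_{t}| \leq e^{-\lambda t/2}$ for $y \in \Delta(x,E,T)$ and $0 \leq t \leq T$;
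\item[2)] $\Delta(x,E,\infty)$ contains every $y$ for which $\sup_{t \geq 0}e^{\lambda t/2}|y_{t}-x_{t}|$ is sufficiently small;
\item[3)] if $(x^{i},E^{i},T_{i}) \to (x,E,\infty)$, then $\Delta(x^{i},E^{i},T_{i}) \to \Delta(x,E,\infty)$ in the $C^{1}$ topology.
\end{enumerate}
\end{lemma}
\begin{proof}
Set $g(t,\xi) := X(x_{t}+\xi)-X(x_{t})-DX(x_{t})\xi$. For $v \in E$, consider the equation
\begin{equation}
\label{EQ:Perron}
\xi(t) = \Phi_{t}v+\int_{0}^{t}\Phi_{t}P\Phi_{s}^{-1}g(s,\xi(s))\,ds-\int_{t}^{T}\Phi_{t}P^{\perp}\Phi_{s}^{-1}g(s,\xi(s))\,ds
\end{equation}
in the space of continuous functions with the norm $\|\xi\| := \sup_{t \leq T}e^{\lambda t/2}|\xi(t)|$. On a small ball $\|\xi\| \leq \varrho_{1}$, we have $|g(s,\xi(s))-g(s,\xi'(s))| \leq C\varrho_{1}e^{-\lambda s}\|\xi-\xi'\|$. By \eqref{EQ:Green}, the right-hand side of \eqref{EQ:Perron} is therefore $C\varrho_{1}$-Lipschitz in $\xi$. So, for small $\varrho_{1} \leq 1$ and $|v| \leq \varrho_{0} \ll \varrho_{1}$, there is a unique solution $\xi_{v}$ in this ball, and the constants do not depend on $(x,E,T)$. The right-hand side has a Lipschitz derivative in $\xi$, so $v \mapsto \xi_{v}$ is $C^{1}$ with a uniformly Lipschitz derivative.

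The function $x_{t}+\xi_{v}(t)$ is a trajectory, and $P\xi_{v}(0)=v$. Thus, the points $x+\xi_{v}(0)$ with $|v| \leq \varrho_{0}$ form a disc satisfying item 1).

Let $T=\infty$, and suppose that $\xi(t)=y_{t}-x_{t}$ has norm at most $\varrho_{1}$. Then $P^{\perp}\Phi_{t}^{-1}\xi(t) \to 0$, and variation of constants shows that $\xi$ solves \eqref{EQ:Perron} with $v=P\xi(0)$. This gives item 2). In item 3), $E$ is $(L,\infty)$-stable by continuity, the discs form a precompact family in the $C^{1}$ topology, and the same uniqueness identifies every limit disc.
\end{proof}

\begin{lemma}
\label{LEM:Pliss}
There is $L$ with the following property for all large $n$. If $q \in \A$ and $\|\wedge^{2}D\varphi^{n}(q)\| \geq e^{-\varepsilon n}$, then there is an $(L,n-k)$-stable subspace at $q_{k}$ for all but at most $n/10$ integers $k \in [0,n)$.
\end{lemma}
\begin{proof}
Let $E$ be spanned by the $d-2$ least expanded singular directions of $D\varphi^{n}(q)$, and set $a_{j} := \ln J_{j}(q,E)$. Then $a_{n} \geq -\varepsilon n$ and $a_{j}-a_{k} \leq 2\varepsilon(j-k)+2\ln K$ for $k \leq j$. Call $k$ bad if $a_{j}-a_{k} < -\theta(j-k)-2\ln K$ for some integer $j \in (k,n]$. Proceeding from left to right, cover the bad integers by $\nu$ disjoint intervals $[k,j)$ of this kind, with total length $b$. Their complement consists of at most $\nu+1$ intervals, so
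\[
-\varepsilon n \leq a_{n} \leq -\theta b-2\nu\ln K+2\varepsilon n+2(\nu+1)\ln K.
\]
Thus, $b \leq 0.03n+C$. If $k$ is not bad, then $E_{k}$ is $(L,n-k)$-stable at $q_{k}$ with $L$ depending only on $K$ and $\lambda$.
\end{proof}

\subsection{Nearly critical values}

The hypothesis of Lemma \ref{LEM:Pliss} fails only for trajectories that end in the set
\[
\mathcal{E}_{n} := \{\varphi^{n}(q) \ | \ q \in \A, \ \|\wedge^{2}D\varphi^{n}(q)\| < e^{-\varepsilon n}\}.
\]
This set is small by the following Sard-type estimate, which does not use mild dissipation.

\begin{lemma}
\label{LEM:Sard}
With $\rho=e^{-\varepsilon n}$, the set $\mathcal{E}_{n}$ can be covered by $C\rho^{-15/4}$ balls of radius $\rho^{2}$.
\end{lemma}
\begin{proof}
By Lemma \ref{LEM:Cover}, $\varphi^{-n}(\mathcal{E}_{n})$ is covered by $C\rho^{-5/2}$ balls of radius $\rho$ centered at its points $q$. The first singular value of $D\varphi^{n}(q)$ is at least $|X(q_{n})|/|X(q)|$, which is bounded away from zero. Hence the second one is at most $C\rho$. By Lemma \ref{LEM:Subexp} and Taylor's formula, the image of each ball lies within distance $\rho^{2}e^{o(n)}$ of a segment of length $\rho e^{o(n)}$. So it is covered by $\rho^{-1}e^{o(n)} \leq C\rho^{-5/4}$ balls of radius $\rho^{2}$.
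\end{proof}

\subsection{A binary tree of trajectories}

Set $\gamma := e^{-\lambda/2}$. Given $n$, we call an integer $k \in [0,n]$ an \textit{$(\alpha,\beta)$-fork} of $q \in \A$ if there is $q' \in \A$ such that
\[
|q'_{k}-q_{k}| \geq \alpha \qquad \text{and} \qquad |q'_{j}-q_{j}| \leq \beta\gamma^{j-k} \quad \text{for} \ k \leq j \leq n.
\]

\begin{lemma}
\label{LEM:Forks}
Let $\A$ be aperiodic and mildly dissipative. Then there is $\alpha \in (0,1]$ such that, for all large $n$, the following holds:
\begin{enumerate}
\item[1)] every $q \in \A$ with $q_{n} \notin \mathcal{E}_{n}$ has at least $n/4$ $(\alpha,1)$-forks in $[0,n/2]$;
\item[2)] there is $p \in \A$ at distance at least $e^{-2\varepsilon n}$ from $\mathcal{E}_{n}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $L$ from Lemma \ref{LEM:Pliss}. For $i=1,2,\ldots$, consider the points $x \in \A$ having an $(L,T)$-stable subspace $E$ with $T \geq i$ such that $\Delta(x,E,T)\cap\A$ lies in the $1/i$-neighborhood of $x$. Let $\mathcal{F}_{i}$ be the closure of this set, and let $\mathcal{F}$ be the intersection of the decreasing sequence $\mathcal{F}_{i}$.

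We claim that $\mathcal{F}$ misses the orbit of every point that belongs to a block and satisfies the conclusion of Proposition \ref{PROP:Sheets}. Suppose that $x \in \mathcal{F}$ lies on such an orbit. After passing to a subsequence, there are triples $(x^{i},E^{i},T_{i})$ as in the definition of $\mathcal{F}_{i}$ that converge to some $(x,E,\infty)$. By \eqref{EQ:Pesin} and item 2) of Lemma \ref{LEM:Disc}, $\Delta(x,E,\infty)$ contains a neighborhood of $x$ in $W(x)$, and hence an essential set $S$ missing $x$. By item 3) of that lemma, for large $i$ the disc $\Delta(x^{i},E^{i},T_{i})$ meets $\A$ at distance at least $\operatorname{dist}(x,S)/2$ from $x^{i}$. This contradiction proves the claim.

Thus, $\bigcup_{t \in [0,1]}\varphi^{t}(\mathcal{F})$ is null for all ergodic measures, and hence for all invariant measures of the flow. By averaging over time, $\mathcal{F}$ is null for all $\varphi^{1}$-invariant measures. Consequently, there is $i$ such that, for all large $n$ and all $q \in \A$, at most $n/10$ of the points $q_{0},\ldots,q_{n-1}$ lie in $\mathcal{F}_{i}$. Indeed, otherwise a limit of empirical measures would be $\varphi^{1}$-invariant and would give mass at least $1/10$ to every $\mathcal{F}_{i}$.

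Set $\alpha := 1/i$, and let $n \geq 2i$. An integer $k \leq n/2$ is an $(\alpha,1)$-fork of $q$ whenever $q_{k} \notin \mathcal{F}_{i}$ and there is an $(L,n-k)$-stable subspace at $q_{k}$. So item 1) follows from Lemma \ref{LEM:Pliss}.

For item 2), take an essential set $S$. All its small translates meet $\A$, so the difference set $\A-S$ has positive volume. Since $S$ lies in a $C^{1}$ disc of codimension two, a ball of radius $\varrho \leq 1$ contributes at most $C\varrho^{2}$ to this volume. Hence the sum of the squared radii in any cover of $\A$ by small balls is bounded away from zero. By Lemma \ref{LEM:Sard}, the $\rho^{2}$-neighborhood of $\mathcal{E}_{n}$ has a cover for which this sum is at most $C\rho^{1/4}$. So it does not contain $\A$ for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TH:Mild}]
Suppose that $\A$ is aperiodic. Take $\alpha$, a large $n$, and $p$ from Lemma \ref{LEM:Forks}, and fix an integer $l$, independent of $n$, with $4\gamma^{l} \leq \alpha/8$.

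We construct a finite binary tree whose vertices are pairs $(q,k)$, where $q \in \A$ and the integer $k$ is called the marker. The root is $(\varphi^{-n}(p),\lfloor n/2\rfloor+l)$. A vertex $(q,k)$ is a leaf if $q$ has no $(\alpha/2,2)$-forks in $[0,k-l]$. Otherwise, let $k'$ be the largest such fork and let $q'$ be a corresponding point. The children of $(q,k)$ are $(q,k')$ and $(q',k')$. Since the markers decrease by at least $l$ at each step, the point $q^{*}$ of any descendant of $(q,k)$ satisfies
\begin{equation}
\label{EQ:Tree}
|q^{*}_{j}-q_{j}| \leq 2\gamma^{j-k'}(1+\gamma^{l}+\gamma^{2l}+\cdots) \leq 4\gamma^{j-k'} \qquad \text{for} \ k' \leq j \leq n.
\end{equation}

First, we bound the number of leaves from above. Consider two leaves that descend from different children $(q,k')$ and $(q',k')$ of one vertex. By \eqref{EQ:Tree}, applied to these children, their trajectories at time $k'$ are within $\alpha/8$ of $q_{k'}$ and $q'_{k'}$, respectively. So they are at least $\alpha/4$ apart at that time. By Lemma \ref{LEM:Subexp}, the points of distinct leaves are $e^{-o(n)}$-separated. Hence there are at most $e^{o(n)}$ leaves.

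Next, let $q^{*}$ be the point of a leaf, and let $k_{0}>\dots>k_{s}$ be the markers along the path to it. By \eqref{EQ:Tree}, $|q^{*}_{n}-p| \leq 4e^{-\lambda n/4} < e^{-2\varepsilon n}$. Thus, $q^{*}_{n} \notin \mathcal{E}_{n}$, and $q^{*}$ has at least $n/4$ $(\alpha,1)$-forks $j \leq n/2$.

Each such $j$ is at distance less than $l$ from some marker. Indeed, $j \leq k_{s}-l$ is impossible for a leaf. Suppose that $k_{i+1}+l \leq j \leq k_{i}-l$, and let $(q,k_{i})$ be the corresponding vertex. Then \eqref{EQ:Tree} gives $|q^{*}_{j'}-q_{j'}| \leq (\alpha/8)\gamma^{j'-j}$ for $j \leq j' \leq n$. So $j$ is an $(\alpha/2,2)$-fork of $q$, which contradicts the maximality of $k_{i+1}$.

It follows that $2l(s+1) \geq n/4$ for every leaf. Therefore, the tree has at least $2^{n/(8l)-1}$ leaves, and we have a contradiction for large $n$.
\end{proof}

\section{Generic finite-parameter families}
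\label{SEC:Generic}

We now prove Theorem \ref{TH:Generic}. We cover the fields having an aperiodic attractor by countably many closed sets. For each of these sets, we find a finite-dimensional space of perturbations, a probe in the sense of \cite{HuntSauerYorke}, almost all of whose small elements move a given family off the set.

\subsection{Stable graphs and contracted covectors}

After a permutation of coordinates, write $\R^{d}=\R^{d-2}\times\R^{2}$. Let $Q \subset \R^{d-2}$ be a closed cube with side $\ell \leq 1$ and center $h^{0}$. For $X \in \mathfrak{T}(\N,\lambda,K)$, we call a $C^{1}$ map $\zeta(h)=(h,w(h))$ from $Q$ into $\N$ \textit{admissible} if $\|Dw\| \leq K$, all tangent spaces of $\zeta(Q)$ are $(K,\infty)$-stable, and
\begin{equation}
\label{EQ:BiLip}
|h-h'|+|\tau-\tau'| \leq K|\varphi^{\tau}(\zeta(h))-\varphi^{\tau'}(\zeta(h'))| \qquad \text{for} \ h,h' \in Q \ \text{and} \ \tau,\tau' \in [0,1].
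\end{equation}
The influence of a perturbation $Z$ on such a graph is measured by the seminorm
\[
[Z]_{\zeta} := \sup_{h \in Q}\int_{0}^{\infty}e^{-\lambda t/2}\,(|Z|+\ell\|DZ\|)(\varphi^{t}(\zeta(h)))\,dt.
\]

\begin{lemma}
\label{LEM:Graphs}
There is $C_{*}=C_{*}(\N,\lambda,K)$, independent of $Q$, with the following property. If $\zeta$ and $\zeta'$ are admissible for $X,X' \in \mathfrak{T}$, respectively, then $Dw$ is $C_{*}$-Lipschitz and
\[
\sup_{Q}|\zeta-\zeta'| \leq C_{*}\left(|w(h^{0})-w'(h^{0})|+[X'-X]_{\zeta'}\right).
\]
\end{lemma}
\begin{proof}
Let $E$ and $E'$ be the tangent spaces at $y=\zeta(h)$ and $y'=\zeta'(h')$, and let $v' \in E'$ be a unit vector. By \eqref{EQ:Green}, $\|P^{\perp}\Phi_{t}^{-1}\|\,|\Phi'_{t}v'| \leq Ce^{-0.9\lambda t}$. Differentiating $P^{\perp}\Phi_{t}^{-1}\Phi'_{t}v'$, we therefore obtain
\[
P^{\perp}v' = -\int_{0}^{\infty}P^{\perp}\Phi_{t}^{-1}\left(DX'(y'_{t})-DX(y_{t})\right)\Phi'_{t}v'\,dt.
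\]
The middle factor has norm at most $\|D(X'-X)(y'_{t})\|+K|y_{t}-y'_{t}|$. Using \eqref{EQ:Compare} and the bound on the slopes, we get
\[
\|Dw(h)-Dw'(h')\| \leq C\left(|\zeta(h)-\zeta'(h')|+\ell^{-1}[X'-X]_{\zeta'}\right).
\]
For $X'=X$ and $\zeta'=\zeta$, this is the first claim. For the second, set $h'=h$ and apply Gronwall's inequality along the segments from $h^{0}$, whose lengths are at most $\sqrt{d}\,\ell$.
\end{proof}

For a covector $\omega$ at a point $p$ whose backward trajectory stays in $\N$, set $\omega_{t} := \omega\circ D\varphi^{t}(p_{-t})$ for $t \geq 0$. We call $p$ \textit{regular} if $\sup_{t \geq 0}e^{\lambda t/2}|\omega_{t}|<\infty$ for all $\omega$ in some $(d-2)$-dimensional space. This property is invariant under the flow.

\begin{lemma}
\label{LEM:Regular}
If $\A$ is aperiodic, then its nonregular points form a set of zero two-dimensional Hausdorff measure.
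\end{lemma}
\begin{proof}
By Lemma \ref{LEM:Sard}, the points lying in infinitely many $\mathcal{E}_{n}$ form such a set. For any other $p \in \A$, we argue as in the proof of the multiplicative ergodic theorem in \cite{Ruelle}. For large $n$, the singular values of the map $\omega \mapsto \omega_{n}$ satisfy
\[
s_{1}(n) \leq Ke^{\varepsilon n}, \qquad s_{2}(n) \geq K^{-1}e^{-2\varepsilon n}, \qquad s_{3}(n) \leq Ke^{(\varepsilon-\lambda)n}.
\]
Let $V_{n}$ be spanned by its $d-2$ least expanded singular directions. For a unit $\omega \in V_{n}$, we have $|\omega_{n+1}| \leq Cs_{3}(n)$, so $\operatorname{dist}(\omega,V_{n+1}) \leq Cs_{3}(n)/s_{2}(n+1) \leq Ce^{(3\varepsilon-\lambda)n}$. Thus, $V_{n}$ converges at this rate to a subspace $V$, and $|\omega_{n}| \leq Ce^{(4\varepsilon-\lambda)n}|\omega|$ for $\omega \in V$.
\end{proof}

\subsection{Closed sets of exceptional fields}

Let $\zeta$ be admissible for $X \in \mathfrak{T}$. By a \textit{test pair} we mean a point $h \in Q$ and a covector $\omega$ at $p=\zeta(h)$ such that the backward trajectory of $p$ stays in $\N$ and
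\begin{equation}
\label{EQ:Test}
|\omega_{t}| \leq Ke^{-\lambda t/2} \quad \text{for} \ t \geq 0, \qquad \omega(\partial_{j}\zeta(h))=0 \quad \text{for} \ 2 \leq j \leq d-2.
\end{equation}
For such a pair, we consider the Melnikov-type integral $I_{h,\omega}(Z) := \int_{0}^{\infty}\omega_{t}(Z(p_{-t}))\,dt$. Set
\[
M := 5m+10 \qquad \text{and} \qquad \kappa := \frac{1}{2M(1+KC_{*})}.
\]
Fix $(\N,\lambda,K)$, a permutation of coordinates, a cube $Q$, a number $\beta>0$, and smooth fields $Y_{1},\ldots,Y_{M}$. Let $\mathfrak{B}$ be the set of $X \in \mathfrak{T}$ having an admissible $\zeta$ with the following properties:
\begin{description}
\item[(B1)] $[Y_{j}]_{\zeta} \leq \kappa$ for all $j$.
\item[(B2)] For each $i \leq M$, there is a compact set $G_{i} \subset \R$ of Lebesgue measure at least $\beta$ such that every $s \in G_{i}$ admits a test pair with first coordinate $h_{1}=s$ and $|I_{h,\omega}(Y_{j})-\delta_{ij}| \leq \kappa$ for all $j$.
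\end{description}
The set $\mathfrak{B}$ is closed under $C^{2}$ convergence on compact sets. Indeed, admissible maps form a $C^{1}$-precompact family by Lemma \ref{LEM:Graphs}, Lebesgue measure is upper semicontinuous under Hausdorff convergence, and the integrals converge by dominated convergence.

We take $\N$ from a countable $C^{1}$-dense family of domains, and the fields $Y_{j}$ from a countable $C^{1}$-dense family of smooth fields. We also require $\lambda$, $K$, $\beta$, and the vertices of $Q$ to be rational. Then there are only countably many sets $\mathfrak{B}$.

\begin{lemma}
\label{LEM:Exceptional}
Every $C^{2}$ field with an aperiodic attractor belongs to one of the sets $\mathfrak{B}$.
\end{lemma}
\begin{proof}
A domain that is $C^{1}$-close to a trapping region is a trapping region with the same attractor. So we may take $\N$ from the countable family. By Theorem \ref{TH:Mild}, there is an ergodic $\mu$ such that, for almost every $x$, the component of $x$ in $W(x)\cap\A$ is nontrivial. By local compactness, each neighborhood of $x$ in $W(x)$ then contains a nondegenerate continuum lying in $\A$. Fix a typical $x$ in a block.

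We claim that $\ln J_{t}(y,T_{y}W(x))=o(t)$ uniformly in $y \in \Wl(x)$. This quantity is the integral over $s \in [0,t]$ of the trace of the compression of $DX(y_{s})$ to $(T_{y_{s}}W(x_{s}))^{\perp}$. For $y=x$, it is $o(t)$ by the Oseledets theorem, since $\chi_{1}+\chi_{2}=0$. If $s$ is large and $x_{s}$ lies in a given finite union of blocks, then $\varphi^{s}(\Wl(x))$ is a small piece of $\Wl(x_{s})$. At such times, the integrands for $y$ and $x$ differ by $o(1)$, uniformly in $y$. The density of the remaining times can be made arbitrarily small, which proves the claim.

Thus, after a permutation of coordinates, a small neighborhood of $x$ in $W(x)$ is the image of a map $\zeta$ on a cube $Q_{0}$ that is admissible for all large $K$. Its interior contains a continuum $\mathcal{C} \subset \A$ on which, we may assume, $h_{1}$ is not constant. By Lemma \ref{LEM:Regular}, \eqref{EQ:BiLip}, and the invariance of regularity, for almost every $s$ the slice $\zeta(\{h_{1}=s\})$ contains no nonregular points of $\A$. At a regular point, the $d-3$ linear conditions in \eqref{EQ:Test} have a nonzero solution in the $(d-2)$-dimensional space of contracted covectors.

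We can therefore fix $K$ so large that the compact set $\mathcal{S}$ of test pairs with $\zeta(h) \in \mathcal{C}$ and $|\omega|=1$ has $h_{1}$-projection of positive measure. This also fixes $\kappa$. Let $\mathcal{S}_{0}$ consist of the pairs all of whose neighborhoods in $\mathcal{S}$ have $h_{1}$-projection of positive measure. The projection of $\mathcal{S}\setminus\mathcal{S}_{0}$ is null, so that of $\mathcal{S}_{0}$ is not.

For arbitrarily small $\varrho$, there are $M$ pairs $(h^{i},\omega^{i}) \in \mathcal{S}_{0}$ with $\varrho/(2M) \leq |h^{i}-h^{j}| \leq 2\varrho$ for $i \neq j$. Otherwise, the part of the $h$-projection of $\mathcal{S}_{0}$ in any ball of small radius $\varrho$ could be covered by $M$ balls of radius $\varrho/(2M)$. By iteration, this projection would have zero length. Enclose the points $h^{i}$ in the interior of a rational cube $Q \subset Q_{0}$ with side $\ell \in [5\varrho,6\varrho]$, and set $p^{i} := \zeta(h^{i})$. Along a sequence $\varrho \to 0$, the sets $\zeta(Q)$ shrink to a point $p^{*} \in \mathcal{C}$.

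The orbit of $p^{*}$ is not periodic and is not tangent to the graph. So the segments $\{p^{i}_{-t} \ | \ 0 \leq t \leq 3\}$ are at mutual distances greater than $c\ell$, where $c>0$ does not depend on $\ell$. Choose smooth fields $Y_{i}$ supported in the $c\ell$-neighborhoods of $\{p^{i}_{-t} \ | \ 1 \leq t \leq 2\}$ such that
\[
\int_{0}^{3}\omega^{i}_{t}(Y_{i}(p^{i}_{-t}))\,dt=1 \qquad \text{and} \qquad |Y_{i}|+\ell\|DY_{i}\| \leq C
\]
with $C$ independent of $\ell$. For this, one can take a constant vector multiplied by a cutoff function of a tube around a short subsegment of fixed length.

Given $T$, for small $\ell$ the supports of the fields $Y_{j}$ miss $\varphi^{t}(\zeta(Q))$ for $t \in [-T,-3]\cup[0,T]$. Hence $[Y_{j}]_{\zeta}$ and $|I_{h^{i},\omega^{i}}(Y_{j})-\delta_{ij}|$ are at most $Ce^{-\lambda T/2}$, which is less than $\kappa$ for large $T$. These strict inequalities persist when the fields $Y_{j}$ are replaced by close members of the countable family. They also persist on a compact neighborhood of $(h^{i},\omega^{i})$ in $\mathcal{S}$, whose $h_{1}$-projection serves as $G_{i}$.
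\end{proof}

\subsection{The measure of exceptional perturbations}

It remains to show that the fields $Y_{j}$ act independently on the conditions defining $\mathfrak{B}$.

\begin{lemma}
\label{LEM:Null}
Fix one of the sets $\mathfrak{B}$ and a family $\{X_{a}\} \in \mathfrak{X}^{2}_{m}$. Then the set $\mathcal{B}$ of $b \in [-1,1]^{M}$ such that $X_{a}+\sum_{j}b_{j}Y_{j} \in \mathfrak{B}$ for some $a \in [0,1]^{m}$ has Lebesgue measure zero.
\end{lemma}
\begin{proof}
For each $b \in \mathcal{B}$, choose $a$, $\zeta$, the sets $G_{i}$, and a test pair for each point of each $G_{i}$, as in (B2). Let
\[
\mathcal{Z} := \{(b,s,\tau) \ | \ b \in \mathcal{B}, \ s \in G_{1}\times\dots\times G_{M}, \ \tau \in [0,1]^{M}\} \subset \R^{3M}.
\]
Its fibers over $\mathcal{B}$ have measure at least $\beta^{M}$. By Fubini's theorem, it suffices to cover $\mathcal{Z}$ by boxes of arbitrarily small total volume. An element of $\mathcal{Z}$ determines a field $X=X_{a}+\sum_{j}b_{j}Y_{j}$, test pairs $(h^{i},\omega^{i})$ with $h^{i}_{1}=s_{i}$, and points $p^{i}=\zeta(h^{i})$.

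Take a large $n$ and set $\rho := e^{-\lambda n/4}$, so that $\rho e^{2\varepsilon n} \leq \rho^{0.99}$. Below, constants do not depend on $n$. Divide the range of $(a,w(h^{0}),b)$ into at most $C\rho^{-2m-4-M}$ cells, with sides $\rho^{2}$ in $a$ and $w(h^{0})$ and with sides $\rho$ in $b$. Two fields from one cell differ by at most $C\rho$ in the $C^{1}$ norm near $\N$. Apply Lemma \ref{LEM:Cover} to one of them and \eqref{EQ:Compare} to the others. We obtain $C\rho^{-5/2}$ balls of radius $C\rho e^{\varepsilon n}$ that cover $\varphi^{n}(\N)$ for all the chosen fields in this cell.

Assign to an element of $\mathcal{Z}$ its cell and, for each $i$, one of these balls containing $\varphi^{\tau_{i}-n}(p^{i})$. Consider two elements with the same assignment, and mark the objects related to the second by primes. Fix $i$ and omit it from $h^{i}$, $\omega^{i}$, $p^{i}$, and $\tau_{i}$. By \eqref{EQ:Compare}, we have $|p_{\tau-t}-p'_{\tau'-t}| \leq C\rho^{0.99}$ for $0 \leq t \leq n$. Lemma \ref{LEM:Graphs} gives $\sup|\zeta-\zeta'| \leq C\rho$. So the case $t=0$ and \eqref{EQ:BiLip} imply that
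\begin{equation}
\label{EQ:Close}
|h-h'|+|\tau-\tau'| \leq C\rho^{0.99}, \quad \text{and hence} \quad |p_{-t}-p'_{-t}| \leq C\rho^{0.99} \quad \text{for} \ 0 \leq t \leq n-1.
\end{equation}
In particular, the elements with a given assignment can be divided into at most $C\rho^{-1.01M}$ classes, within each of which $|s_{i}-s'_{i}| \leq \rho^{2}$ for all $i$.

Suppose that the two elements lie in one class, and write $\|b-b'\| := \sum_{j}|b_{j}-b'_{j}|$. We estimate $\omega(p'-p)$ in two ways. With $\xi_{t} := p'_{-t}-p_{-t}$, differentiation of $\omega_{t}(\xi_{t})$ gives
\[
\omega(p'-p) = \omega_{n-1}(\xi_{n-1})+\int_{0}^{n-1}\omega_{t}\left(X'(p'_{-t})-X(p_{-t})-DX(p_{-t})\xi_{t}\right)dt.
\]
By \eqref{EQ:Close}, the vector in parentheses equals $\sum_{j}(b'_{j}-b_{j})Y_{j}(p_{-t})+O(\rho^{1.98})$. Since $e^{-\lambda n/2}=\rho^{2}$, it follows from \eqref{EQ:Test} and (B2) that
\begin{equation}
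\label{EQ:Past}
|\omega(p'-p)-(b'_{i}-b_{i})| \leq \kappa\|b-b'\|+C\rho^{1.98}.
\end{equation}

On the other hand, $p'-p=(\zeta(h')-\zeta(h))+(\zeta'(h')-\zeta(h'))$. The value of $\omega$ on the first summand is $O(\rho^{1.98})$, because $D\zeta$ is Lipschitz, $|h_{1}-h'_{1}| \leq \rho^{2}$, and $\omega$ annihilates $\partial_{j}\zeta(h)$ for $j \geq 2$. The second summand is estimated by Lemma \ref{LEM:Graphs} and (B1). Thus,
\begin{equation}
\label{EQ:Future}
|\omega(p'-p)| \leq KC_{*}\kappa\|b-b'\|+C\rho^{1.98}.
\end{equation}
Combine \eqref{EQ:Past} with \eqref{EQ:Future} and sum over $i$. By the choice of $\kappa$, this yields $\|b-b'\| \leq C\rho^{1.98}$.

Therefore, each class lies in a box of volume $C\rho^{(1.98+2+0.99)M}$. There are at most $C\rho^{-2m-4-(1+2.5+1.01)M}$ classes. The total volume is at most $C\rho^{0.46M-2m-4}$, which tends to zero because $M=5m+10$.
\end{proof}

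\begin{proof}[Proof of Theorem \ref{TH:Generic}]
For each set $\mathfrak{B}$, the families that miss it form an open subset of $\mathfrak{X}^{r}_{m}$, since $\mathfrak{B}$ is closed and $[0,1]^{m}$ is compact. This subset is dense by Lemma \ref{LEM:Null}. The intersection of these countably many subsets is residual. By Lemma \ref{LEM:Exceptional}, no member of a family in this intersection has an aperiodic attractor.
\end{proof}

\begin{proof}[Proof of Corollary \ref{COR:Torus}]
The conditions on the field are open, and hyperbolic periodic orbits persist. By Theorem \ref{TH:Generic} with $m=0$ and Proposition \ref{PROP:H2}, a dense set of such fields have a periodic orbit in $\N$. Let $\pi$ be the nearest-point projection onto this orbit. Adding the field $c(x-\pi(x))$, cut off away from the orbit, preserves the orbit and multiplies its nontrivial multipliers by $e^{cT}$, where $T$ is the period. So the orbit is hyperbolic for all small $c \neq 0$.
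\end{proof}

\begin{remark}
Mild dissipation was used only to obtain \eqref{EQ:Sides}. Consequently, a $C^{2}$ field of negative divergence on a trapping solid torus without equilibria and periodic orbits, if it exists, has a very special form. All its ergodic measures have a double zero exponent, and for one of them, almost every strong stable curve has an entire branch inside the attractor. It would be interesting to decide whether this can happen, in particular for real-analytic fields.
\end{remark}

\end{document}
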